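\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\Alg}{\mathcal{A}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}

\begin{document}
\title[A sharp multiplier theorem on semisimple Lie groups]{Quasi-split groups and a sharp multiplier theorem on semisimple Lie groups}
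\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $L^p$ spectral multiplier theorem is proved for the sub-Laplacian determined by the Cartan decomposition of a noncompact semisimple Lie group $G$ of arbitrary rank. When $G$ is quasi-split, any order of smoothness above the Euclidean one, $(\dim G)\,|1/p-1/2|$, suffices, and this is sharp. For every other $G$, a strictly larger order is necessary when $p$ is close to $1$. The proof rests on Plancherel estimates with weights adapted to chains of centralisers in a maximal compact subgroup.
\end{abstract}

\maketitle

\section{Introduction}

A function of the Laplacian on $\R^d$ is bounded on $L^p$ as soon as it satisfies a scale-invariant smoothness condition of order greater than $d\,|1/p-1/2|$. For a sub-Laplacian, general methods give a similar statement with $d$ replaced by a larger number, the homogeneous dimension. It has been known since the 1990s that the topological dimension is sometimes enough, and it is a basic open problem to understand when this happens. Here we answer this question for the canonical sub-Laplacians on noncompact semisimple Lie groups.

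Let $G$ be a connected real semisimple Lie group with finite centre and no compact factors. Let $\theta$ be a Cartan involution, $\fg=\fk\oplus\fp$ the corresponding decomposition of the Lie algebra, and $K$ the maximal compact subgroup with Lie algebra $\fk$. We give $\fg$ the inner product $\langle Y,Z\rangle=-\operatorname{tr}(\ad Y\ad\theta Z)$, and set
\[
d_1=\dim\fp,\qquad d_2=\dim\fk,\qquad d=d_1+d_2,\qquad Q=d_1+2d_2.
\]
Take orthonormal bases $\{Y_i\}$ of $\fp$ and $\{T_j\}$ of $\fk$, viewed as left-invariant vector fields. Since $[\fp,\fp]=\fk$, the operator
\[
\opL=-(Y_1^2+\dots+Y_{d_1}^2)
\]
is a sub-Laplacian on $G$, with local homogeneous dimension $Q$. It commutes with right translations by $K$, and on right-$K$-invariant functions it reduces to the Laplace--Beltrami operator of $G/K$. The spectrum of the latter starts at $\rho^2$, where $\rho$ is the length of the half-sum of the positive restricted roots, counted with multiplicity. Applying this to $gK\mapsto\|u(g\,\cdot)\|_{L^2(K)}$, one sees that $\opL\geq\rho^2$ on all of $L^2(G)$. We write functions of $\opL$ as even functions of
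\[
D=\sqrt{\opL-\rho^2}.
\]

Let $1<p<\infty$ and $\gamma=|1/p-1/2|$. By a theorem of Clerc and Stein \cite{CS} on $G/K$, if $F(D)$ is bounded on $L^p(G)$, then $F$ extends holomorphically to the strip $|\Im z|<2\rho\gamma$. This dictates the form of the smoothness condition. For $s>0$, let $C^s$ be the H\"older space of order $s$, and for a function $f$ on $\R$ put
\[
\|f\|_{(s)}=\|f\|_{C^s([-2,2])}+\sup_{|t|\geq1}\|f(t\,\cdot)\|_{C^s([1/2,2])}.
\]
For an even holomorphic function $F$ on the strip $|\Im z|<W$, put
\[
\|F\|_{W,s}=\sup_{|y|<W}\|F(\cdot+iy)\|_{(s)}.
\]

Finally, let $\fa$ be a maximal abelian subspace of $\fp$, let $\fm$ be its centraliser in $\fk$, and define
\[
m=\dim\fm-\rank\fm.
\]
The group $G$ is \emph{quasi-split} if $\fm$ is abelian, that is, if $m=0$. All split groups, such as $\mathrm{SL}(n,\R)$ and $\mathrm{Sp}(2n,\R)$, and all complex groups are quasi-split. So are $\mathrm{SU}(n,n)$, $\mathrm{SU}(n+1,n)$, $\mathrm{SO}_0(n+2,n)$ and $\mathrm{E}_{6(2)}$.

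\begin{thm}\label{thm:main}
Let $1<p<\infty$. If $W>2\rho\gamma$ and $s>(d+m)\gamma$, then
\begin{equation}\label{eq:main}
\|F(D)\|_{L^p\to L^p}\leq C\,\|F\|_{W,s}
\end{equation}
for all even holomorphic functions $F$ on the strip $|\Im z|<W$.
\end{thm}

The second main result goes in the opposite direction. By duality we may confine ourselves to $p\leq2$.

\begin{thm}\label{thm:nec}
Suppose that \eqref{eq:main} holds for some $p\in(1,2]$, $W>0$ and $s>0$. Then $s\geq d\gamma$. If $G$ is not quasi-split, then moreover
\[
s\geq\frac{d+1}{2}-Q\Bigl(1-\frac1p\Bigr).
\]
\end{thm}

The last quantity exceeds $d\gamma$ when $1-1/p<1/(2d_2)$. Hence we obtain the following characterisation.

\begin{cor}
The estimate \eqref{eq:main} holds for all $p\in(1,\infty)$, $W>2\rho\gamma$ and $s>d\gamma$ if and only if $G$ is quasi-split. In that case neither $2\rho\gamma$ nor $d\gamma$ can be lowered.
\end{cor}

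We do not treat the endpoint values of $W$ and $s$, nor do we determine the exact critical order for groups that are not quasi-split.

Multipliers on $G/K$ have been studied extensively; see, for example, \cite{CS,T,A}. Much less is known about sub-Laplacians on $G$ itself. Ludwig, M\"uller and Souaifi \cite{LMS} showed that they are all of holomorphic $L^p$-type. Ricci and Wr\'obel \cite{RW} proved a multiplier theorem for $\opL$ on $\mathrm{SL}(2,\R)$, acting on functions of a fixed $K$-type, where $\opL$ becomes elliptic. When all $K$-types are present, the finite propagation speed method of \cite{CGT,T} leads to the condition $s>Q\gamma$, which corresponds to the theorem of Christ \cite{C} and Mauceri and Meda \cite{MaMe} on stratified groups. Note that $d+m<Q$ for every $G$. As far as we know, the literature contains no result with $d$ in place of $Q$ for any of these groups, including $\mathrm{SL}(2,\R)$.

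That the topological dimension may suffice was discovered by Hebisch \cite{H} and by M\"uller and Stein \cite{MS}, for Heisenberg and related groups. Later examples include $\mathrm{SU}(2)$ \cite{CoSi}, the complex and quaternionic spheres \cite{CKS,ACMM}, the free $2$-step group on three generators \cite{MM32}, which is the local model of $\mathrm{SL}(2,\C)$, and the Engel group \cite{HY}. Martini, M\"uller and Nicolussi Golo \cite{MMN} proved that the order $d\gamma$ is always necessary, and the first assertion of Theorem \ref{thm:nec} is a consequence of their result. Recently Yang \cite{Y} constructed sub-Laplacians on a $2$-step group for which this order is not sufficient. Our results show that both behaviours occur among the classical groups, and that a familiar algebraic condition separates them.

Theorem \ref{thm:main} follows by standard arguments from the next estimate, which is proved in Section \ref{s:mult}.

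\begin{prp}\label{prp:kernel}
For every $\varepsilon>0$ there is a constant $C$ with the following property. Let $\lambda\geq1$ and $\ell\geq1/\lambda$. If $F$ is an even function on $\R$ whose Fourier transform is supported in $[-\ell,\ell]$, and $|F(z)|\leq(1+|z|/\lambda)^{-Q}$ for all $z\in\R$, then
\[
\|F(D)\|_{L^1\to L^1}\leq C\,(\ell\lambda)^{(d+m)/2+\varepsilon}\,(1+\ell)^C\,e^{\rho\ell}.
\]
\end{prp}

As in \cite{H,CoSi,CKS,ACMM}, the gain over $Q$ comes from weighted $L^2$ estimates for kernels, obtained with the help of vertical vector fields that commute with the operator. In those works one weight, which measures horizontal displacement, is enough. In our setting, the momentum $\mu\in\fk$ of a wave may be large while $\ad\mu$ has a kernel on $\fp$, and then the wave travels far. We therefore split the kernel into pieces, each with a definite momentum and with its own weight. The weight confines the piece to a neighbourhood of a chain of subgroups that almost centralise $\mu$. We then compare the number of pieces with the volume that they occupy together. The balance between the two is governed by the difference between the numbers of weights of a torus on $\fk$ and on $\fp$, and this difference is at most $m$. When $m>0$, we show in Section \ref{s:nec} that the balance is really unfavourable near a suitable line in $\fm$.

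\subsection*{Notation}
We write $a\lesssim b$ if $a\leq Cb$, and $a\simeq b$ if also $b\lesssim a$. Positive constants $c,C$ may change from line to line. They may depend on $G$ and on exponents and orders of differentiation, but never on scale parameters or momenta. A superscript on a Lie algebra or group, as in $\fp^{\ff}$ or $K^{\ff}$, denotes a centraliser, and $\ominus$ denotes an orthogonal complement. For the structure theory of $G$ we refer to \cite{K}.

\section{Polar coordinates and centralisers}

Every $g\in G$ may be written uniquely as $g=\kappa\exp X$, where $\kappa\in K$ and $X\in\fp$. We regard $\kappa$ and $X$ as functions on $G$, and set $A=\ad X$, which is a symmetric operator on $\fg$. Haar measure is given by
\begin{equation}\label{eq:haar}
dg=\det\Bigl(\frac{\sinh A}{A}\Big|_{\fp}\Bigr)\,d\kappa\,dX\leq e^{2\rho|X|}\,d\kappa\,dX.
\end{equation}
Let $\vartheta=\kappa^{-1}d\kappa$, and let $\tilde Y$ be the right-invariant vector field associated with $Y\in\fg$.

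\begin{lem}\label{lem:fields}
Let $Y,Z\in\fp$, $T\in\fk$ and $Y'=\Ad(\kappa^{-1})Y$. Then
\begin{align*}
dX(Y)&=(A\coth A)Y, & dX(\tilde Y)&=(A/\sinh A)Y', & dX(T)&=[X,T],\\
\vartheta(Y)&=\tanh(A/2)Y, & \vartheta(\tilde Y)&=-\tanh(A/2)Y', & \vartheta(T)&=T.
\end{align*}
Moreover, as vector fields on $G$,
\begin{equation}\label{eq:static}
\sum_j\langle[X,Z],T_j\rangle T_j=\sum_i\langle(A\coth A)Z,Y_i\rangle Y_i-\sum_i\Bigl\langle\Ad(\kappa)\frac{A}{\sinh A}Z,Y_i\Bigr\rangle\tilde Y_i.
\end{equation}
\end{lem}
\begin{proof}
The components of $g^{-1}dg=e^{-A}\vartheta+A^{-1}(1-e^{-A})\,dX$ in $\fk$ and $\fp$ are
\[
(\cosh A)\vartheta+\frac{1-\cosh A}{A}\,dX\qquad\text{and}\qquad-(\sinh A)\vartheta+\frac{\sinh A}{A}\,dX.
\]
Solving for $\vartheta$ and $dX$ gives the formulas for $Y$ and $T$. At the point $g$, the field $\tilde Y$ agrees with the left-invariant field $e^{-A}Y'$, whence the formulas for $\tilde Y$. If we take $Y'=(A/\sinh A)Z$, then $e^{-A}Y'=(A\coth A)Z-AZ$, which is \eqref{eq:static}.
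\end{proof}

Let $|g|$ be the Carnot--Carath\'eodory distance of $g$ from the identity. By the lemma, $|X|$ is $1$-Lipschitz for this distance, and integration of $\vartheta$ along horizontal curves gives
\begin{equation}\label{eq:ball}
|X(g)|\leq|g|,\qquad\dist(\kappa(g),1)\lesssim|g|^2.
\end{equation}
Here $K$ carries its bi-invariant Riemannian distance.

We shall use two analytic facts. First, the kernel of $\cos(tD)$ is supported where $|g|\leq|t|$ \cite{Me}. Second, the heat kernel $p_t$ of $\opL$ satisfies
\begin{equation}\label{eq:heat}
|Y^I\tilde Y^Jp_t(g)|\lesssim t^{-(Q+|I|+|J|)/2}e^{-c|g|^2/t},\qquad\int_Ge^{-c|g|^2/t}\,dg\lesssim t^{Q/2}
\end{equation}
for $0<t\leq1$ and all words $I,J$. When $J$ is empty, see \cite[Chapter V]{VSC}. The general case follows because $p_t=p_{t/2}*p_{t/2}$ and $p_t(g^{-1})=p_t(g)$. Note also that $p_t$ is invariant under conjugation by $K$.

Fix a maximal abelian subspace $\ft$ of $\fk$, and regard the weights of $\ft$ on $\fg_\C$ as real linear forms. A \emph{flat} is an intersection of kernels of weights, the empty intersection being $\ft$. There are finitely many flats. For each of them, define
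\[
a(\ff)=\dim\fk-\dim\fk^{\ff},\qquad b(\ff)=\dim\fp-\dim\fp^{\ff}.
\]

\begin{lem}\label{lem:flats}
Let $\ff$ be a flat.
\begin{enumerate}[label=(\roman*)]
\item The space $\fk^{\ff}\ominus\ff$ contains $[\fp^{\ff},\fp^{\ff}]$, and is the Lie algebra of a closed connected subgroup $K_{\ff}$, which is normalised by $K^{\ff}$.
\item $a(\ff)-b(\ff)\leq m$.
\end{enumerate}
\end{lem}
\begin{proof}
(i). The inclusion follows from the invariance of the Killing form. The space $\fk^{\ff}\ominus\ff$ is $K^{\ff}$-invariant and equals $[\fk^{\ff},\fk^{\ff}]+(\ft\ominus\ff)$. The inner product on $\ft$ is the sum of the squares of the weights. Hence $\ft\ominus\ff$, like $\ff$, is rational with respect to the unit lattice, and so $K_{\ff}$ is closed.

(ii). The restricted root decomposition shows that
\begin{equation}\label{eq:signature}
\dim\fk-\dim\fp=\dim\fm-\dim\fa.
\end{equation}
The subalgebra $\fg^{\ff}$ is reductive and $\theta$-stable, and contains a Cartan subalgebra of $\fg$. Let $\fa'$ and $\fm'$ be its analogues of $\fa$ and $\fm$. Then $\dim\fa'\leq\dim\fa$ and
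\[
\dim\fm'+\dim\fa'\geq\rank\fg_\C=\rank\fm+\dim\fa.
\]
Therefore $\dim\fk^{\ff}-\dim\fp^{\ff}=\dim\fm'-\dim\fa'\geq\rank\fm-\dim\fa$. Subtract this from \eqref{eq:signature}.
\end{proof}

\begin{lem}\label{lem:chain}
Let $N_0\subseteq\dots\subseteq N_J=K$ be closed subgroups, and let $t_0\geq\dots\geq t_{J-1}>0$. The measure of $\{k\in K:\dist(k,N_j)\leq t_j\text{ for all }j<J\}$ is comparable to
\[
\prod_{j<J}\min\{t_j,1\}^{\dim N_{j+1}-\dim N_j},
\]
with constants depending only on the set of subgroups that occur.
\end{lem}
\begin{proof}
If $N_j=N_{j+1}$, then the $j$th condition is redundant, so we may assume that the subgroups are distinct. The $t_{J-1}$-neighbourhood of $N_{J-1}$ has measure comparable to the last factor. Moving a point of it to a nearest point of $N_{J-1}$ changes its distance from $N_j$ by at most $t_{J-1}\leq t_j$. Now use a tubular neighbourhood of $N_{J-1}$ and argue by induction on $J$, with $N_{J-1}$ in place of $K$.
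\end{proof}

\section{Weighted Plancherel estimates}

Throughout this section, $0<h\leq r\leq1$. One should think of $h$ as a wavelength and of $r$ as the distance travelled. We set
\[
R=r/h,\qquad\delta=rh,\qquad x=X/r,\qquad B=h^{-d_1/2}\delta^{-d_2/2},
\]
so that $Br^{Q/2}=R^{d/2}$.

Identify $\fk$ with $\R^{d_2}$ by means of $\{T_j\}$. Fix $\chi\in C_c^\infty(\fk)$, supported in a small ball around $0$. For $\mu\in\Z^{d_2}$, define the function $\phi_\mu$ on $K$, supported near the identity, by
\[
\phi_\mu(\exp\delta y)=\delta^{-d_2}\chi(y)\,e^{i\langle\mu,y\rangle}.
\]
We identify functions on $K$ with measures on $G$. By the Poisson summation formula, we may choose the value $\chi(0)$ so that $\sum_\mu\phi_\mu$ is the Dirac mass at the identity.

For each $\mu$, choose $l_\mu\in K$ such that $\mu'=\Ad(l_\mu^{-1})\mu$ lies in a fixed closed Weyl chamber of $\ft$. Let $I=\lfloor\log_2R\rfloor$. For $1\leq i\leq I$, let $\ff_i(\mu)$ be the intersection of the kernels of the weights $\alpha$ such that $|\alpha(\mu')|\leq2^i$. Put $K_{\mu,0}=\{1\}$ and $K_{\mu,i}=l_\mu K_{\ff_i(\mu)}l_\mu^{-1}$, and define the function $\varpi_\mu$ on $G$ by
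\[
\varpi_\mu=1+|\mu|/R+|x|+|[\mu,x]|+r^{-2}\max_{0\leq i\leq I}2^i\dist(\kappa,K_{\mu,i}).
\]
The aim of this section is to prove the following estimates.

\begin{prp}\label{prp:planch}
Let $\tau\geq1$, and let $\Phi$ be a smooth function supported in $[-2,2]$ such that $|\Phi^{(j)}|\leq C_j(R\tau)^j$ for all $j$. Set $u_\mu=\Phi(h^2D^2)\phi_\mu$.
\begin{enumerate}[label=(\roman*)]
\item For all finite $\Omega\subseteq\Z^{d_2}$, $\ \|\sum_{\mu\in\Omega}u_\mu\|_2\lesssim B\,(\#\Omega)^{1/2}$.
\item For all $n\geq0$ there is $C$ such that $\|\varpi_\mu^nu_\mu\|_2\lesssim BR^2\tau^C$ for all $\mu\in\Z^{d_2}$.
\end{enumerate}
\end{prp}

Fix $\mu$ and an index $0\leq i_0\leq I$, and put $\Lambda=2^{i_0}\leq R$. Every closed subgroup of $K$ is the stabiliser of a vector $v$ in a finite-dimensional unitary representation $\pi$. We make one such choice for $\{1\}$ and one for each $K_{\ff}$, and translate $v$ by $\pi(l_\mu)$ to obtain a vector with stabiliser $K_{\mu,i_0}$. The vector-valued function
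\[
w=\Lambda r^{-2}(\pi(\kappa)v-v)
\]
then satisfies $|w|\simeq\Lambda r^{-2}\dist(\kappa,K_{\mu,i_0})$.

We work with the rescaled operators
\[
P_i=hY_i,\qquad\tilde P_i=h\tilde Y_i,\qquad M_j=\delta T_j-\sqrt{-1}\,\mu_j,\qquad H=\delta D^2.
\]
A \emph{monomial} is a product of operators $P_i,\tilde P_i,M_j$. A \emph{symbol} is a smooth function of $(\kappa,x)\in K\times\fp$ which, together with each of its derivatives, grows at most polynomially in $x$, uniformly in all the parameters. Let $\Alg$ be the class of sums of boundedly many operators $\sigma\Theta$, where $\sigma$ is a symbol and $\Theta$ is a monomial of bounded length.

The functions $z\coth z$, $z/\sinh z$ and $z^{-1}\tanh(z/2)$ are holomorphic and of polynomial growth for $|\Im z|\leq1$. By Cauchy's formula, the entries of $A\coth A$, $A/\sinh A$ and $r^{-1}\tanh(A/2)$ are symbols. So, by Lemma \ref{lem:fields}, the vector fields $rY_i$, $r\tilde Y_i$ and $T_j$ map symbols to symbols, and in particular $\Alg$ is closed under composition.

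\begin{lem}\label{lem:comm}
The following hold, componentwise.
\begin{enumerate}[label=(\roman*)]
\item Multiplication by $[\mu,x]$ belongs to $\Alg$.
\item If $V\in\Alg$, then $[V,w]\in\Alg$.
\item There exists $V\in\Alg$ such that $[H,w+V]\in\Alg$.
\end{enumerate}
\end{lem}
\begin{proof}
(i). Multiply \eqref{eq:static} by $h$. The right-hand side is then in $\Alg$, and the left-hand side is
\[
\sum_j\langle[x,Z],T_j\rangle M_j+\sqrt{-1}\,\langle Z,[x,\mu]\rangle.
\]

(ii). By Lemma \ref{lem:fields}, $rY_iw=\Lambda\sigma_i$, where
\[
\sigma_i=\pi(\kappa)\,d\pi\bigl(r^{-1}\tanh(A/2)Y_i\bigr)v
\]
is a symbol. Hence $[P_i,w]=(\Lambda/R)\sigma_i$ is a symbol. The same goes for $[\tilde P_i,w]$ and for $[M_j,w]=(\Lambda/R)\pi(\kappa)\,d\pi(T_j)v$.

(iii). Write $\equiv$ for equality modulo $\Alg$. For every smooth function $\sigma$,
\[
[H,\sigma]=-2\sum_i(rY_i\sigma)P_i-R^{-1}\sum_i(rY_i)^2\sigma.
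\]
Thus $[H,\sigma]\equiv0$ if $\sigma$ is a symbol, and
\begin{equation}\label{eq:Hw}
[H,w]\equiv-2\Lambda\sum_i\sigma_iP_i.
\end{equation}
If $\Lambda=1$, we may take $V=0$. Otherwise, let $\fq=\Ad(l_\mu)\fp^{\ff_{i_0}(\mu)}$ and $\fq^\perp=\fp\ominus\fq$. Then $\ad\mu$ preserves both spaces, and $|[\mu,Z]|\geq\Lambda|Z|$ for $Z\in\fq^\perp$. We may assume that the basis $\{Y_i\}$ is adapted to this splitting.

Suppose that $Y_i\in\fq$. If also $x\in\fq$, then $\tanh(A/2)Y_i\in[\fq,\fq]$, so $\sigma_i=0$ by Lemma \ref{lem:flats}(i). By Taylor's formula, $\sigma_i$ is a combination of the coordinates of $x$ along $\fq^\perp$, with symbols as coefficients. After multiplication by $\Lambda$, these coordinates are bounded linear combinations of those of $[\mu,x]$. Hence $\Lambda\sigma_i\in\Alg$ by (i), and these terms may be dropped from \eqref{eq:Hw}.

We remove the other terms by the correction which, for a particle in a magnetic field, gives the guiding centre. For $Z\in\fp$ with $|Z|\leq1$,
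\[
[H,hZ]=-\sum_i\bigl(P_i\,\delta[Y_i,Z]+\delta[Y_i,Z]\,P_i\bigr)\equiv-2\sqrt{-1}\sum_i\langle\mu,[Y_i,Z]\rangle P_i,
\]
and $\langle\mu,[Y_i,Z]\rangle=\langle Y_i,[\mu,Z]\rangle$. For $Y_i\in\fq^\perp$, define $Z_i\in\fq^\perp$ by $[\mu,Z_i]=\Lambda Y_i$. Then $|Z_i|\leq1$ and $[H,hZ_i]\equiv-2\sqrt{-1}\,\Lambda P_i$. So
\[
V=\sqrt{-1}\sum_{Y_i\in\fq^\perp}\sigma_i\,hZ_i
\]
has the required property.
\end{proof}

Define the norms
\[
\|u\|_{N,n}=\sum_{\Theta}\sum_{|\beta|\leq n}\|(1+|x|)^N\,\Theta(w^\beta u)\|_2,
\]
where $\Theta$ runs over the monomials of length at most $N$, and $\beta$ is a multi-index. By Lemma \ref{lem:comm}(ii), if $V\in\Alg$, then $\|Vu\|_{N,n}\lesssim\|u\|_{N',n}$ for some $N'$. All the computations below take place in the space of functions for which all these norms are finite.

\begin{lem}\label{lem:prop}
For all $N,n$ there are $N',C$ such that
\[
\|e^{itH}u\|_{N,n}\lesssim(1+|t|)^C\,\|u\|_{N',n}\qquad(t\in\R).
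\]
\end{lem}
\begin{proof}
Suppose first that $n=0$. The $\tilde P_i$ commute with all left-invariant operators, the $M_j$ commute with $H$, and $[M_j,P_i]$ is a bounded combination of the $P_l$. Hence it suffices to show that, for every product $\Theta$ of the $P_i$ and every sufficiently large $k$, the operators
\[
\Theta(1+h^2\opL)^{-k}\qquad\text{and}\qquad e^{itH}(1+h^2\opL)^{-k}
\]
are bounded on $L^2((1+|x|)^{2N}dg)$, with norms $O(1)$ and $O((1+|t|)^C)$.

The first is convolution with a multiple of $\int_0^\infty t^{k-1}e^{-t}\,\Theta p_{th^2}\,dt$. By \eqref{eq:heat}, the norm of $\Theta p_{th^2}$ in $L^1((1+|g|/h)^Ndg)$ is $O(t^{-C})$ when $t\leq1$, with $C$ independent of $k$. When $t>1$ it is $O(t^N)$, as one sees by writing $p_{th^2}$ as a convolution of $\lceil t\rceil$ equal factors and using Minkowski's inequality. Since $|X|$ is $1$-Lipschitz and $h\leq r$, Young's inequality applies.

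The second has the form $f(hD)$, where $f$ is even and $|f^{(j)}|\lesssim(R(1+|t|))^j$ for $j\leq N+1$. Write $f=\sum_{l\geq0}f_l$, where the Fourier transform of $f_l$ is supported in $[-2^lR,2^lR]$ and $\|f_l\|_\infty\lesssim2^{-l(N+1)}(1+|t|)^{N+1}$. The operator $f_l(hD)$ enlarges supports by at most $2^lr$. Cutting $G$ into shells of width $2^l$ in $|x|$, we see that its weighted norm is $O(2^{lN}\|f_l\|_\infty)$, and we may sum over $l$.

For $n>0$ we use induction. Let $V$ be as in Lemma \ref{lem:comm}(iii). By Duhamel's formula,
\[
we^{itH}u=e^{itH}(w+V)u-Ve^{itH}u+i\int_0^te^{i(t-t')H}[w+V,H]\,e^{it'H}u\,dt'.
\]
Since $V$ and $[w+V,H]$ belong to $\Alg$, the inductive hypothesis bounds the norm $\|\cdot\|_{N,n-1}$ of each term on the right by $C(1+|t|)^C\|u\|_{N',n}$.
\end{proof}

\begin{lem}\label{lem:data}
For all $\phi\in L^2(K)$, $\ \|e^{-h^2\opL}\phi\|_2\lesssim h^{-d_1/2}\|\phi\|_{L^2(K)}$. Moreover, for all $N,n,k$,
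\[
\|e^{-h^2\opL}\phi_\mu\|_{N,n}\lesssim B\,(1+|\mu|/R)^{-k}.
\]
\end{lem}
\begin{proof}
For $c>0$, put
\[
\Gamma\phi(g)=\int_K|\phi(l)|\,h^{-Q}e^{-c|l^{-1}g|^2/h^2}\,dl.
\]
The integral of this kernel in $g$ is $O(1)$. By \eqref{eq:ball}, the set of $l\in K$ such that $|l^{-1}g|\leq t$ has measure $O(t^{2d_2})$, so the integral in $l$ is $O(h^{-d_1})$. Schur's test gives $\|\Gamma\phi\|_2\lesssim h^{-d_1/2}\|\phi\|_{L^2(K)}$, and the first claim follows from \eqref{eq:heat}.

In the coordinates $y$ used to define $\phi_\mu$, the field $\delta T_j$ is $\partial_j$ plus $\delta$ times a field with uniformly smooth coefficients. Moreover $\delta|\mu|\leq|\mu|/R$. So a product of the $M_j$ maps $\phi_\mu$ to a function $\phi$ of the same form, with an amplitude whose derivatives are all $O((1+|\mu|/R)^C)$. If $|\mu|\geq R$, then, by the oscillation of $e^{i\langle\mu,y\rangle}$, for any $k$ we may write $\phi$ as a sum of products of at most $k$ of the $\delta T_j$, applied to functions of the same form with amplitudes smaller by the factor $|\mu|^{-k}$. Now the $T_j$ commute with $e^{-h^2\opL}$, and $\delta T_j$ is $R$ times a linear combination of the $[P_i,P_l]$. Consequently, by \eqref{eq:heat}, for all monomials $\Theta$ and all $k$,
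\[
|\Theta e^{-h^2\opL}\phi_\mu|\lesssim(1+|\mu|/R)^{-k}\,\delta^{-d_2}\,\Gamma\mathbf{1}_{\{\dist(\cdot,1)\leq\delta\}}.
\]
If $g=lg'$ and $\dist(l,1)\leq\delta$, then \eqref{eq:ball} gives $|x(g)|\leq|g'|/h$ and
\[
|w(g)|\lesssim Rr^{-2}(\delta+|g'|^2)\leq1+|g'|^2/h^2.
\]
Thus powers of $|x|$ and $|w|$ are absorbed by decreasing $c$. By Lemma \ref{lem:comm}(ii) the order of $\Theta$ and $w^\beta$ is immaterial, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:planch}]
We have $\Phi(h^2D^2)=\Psi(H)e^{-h^2\opL}$, where $\Psi(z)=\Phi(z/R)e^{z/R+h^2\rho^2}$. Part (i) follows from the boundedness of $\Psi$, Lemma \ref{lem:data}, and the bound $\|\sum_{\mu\in\Omega}\phi_\mu\|^2_{L^2(K)}\lesssim\delta^{-d_2}\#\Omega$ given by Parseval's identity.

Next, $\Psi$ is supported in $[-2R,2R]$ and $|\Psi^{(j)}|\lesssim\tau^j$, so $|\hat\Psi(t)|\lesssim R\tau^j(1+|t|)^{-j}$ for all $j$. By Fourier inversion and Lemmas \ref{lem:prop} and \ref{lem:data},
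\[
\|u_\mu\|_{N,n}\lesssim BR\tau^C(1+|\mu|/R)^{-n}.
\]
In view of Lemma \ref{lem:comm}(i), for $N$ large this controls the $n$th power of every term in the definition of $\varpi_\mu$. Summing over the $I+1\lesssim R$ values of $i_0$ gives part (ii).
\end{proof}

\section{The multiplier theorem}\label{s:mult}

We keep the notation of the previous section, and fix a small $\varepsilon>0$. We call $(\ff_1(\mu),\dots,\ff_I(\mu))$ the \emph{type} of $\mu$. It is a decreasing sequence of flats, so the number of types is $O((1+I)^{\dim\ft})$. Write $|E|$ for the measure of $E\subseteq G$ with respect to $d\kappa\,dX$.

\begin{lem}\label{lem:count}
Let $\Omega$ be the set of $\mu\in\Z^{d_2}$ of a given type such that $|\mu|\leq R^{1+\varepsilon}$, and let $E_\Omega=\bigcup_{\mu\in\Omega}\{\varpi_\mu\leq R^\varepsilon\}$. Then
\[
\#\Omega\;|E_\Omega|\lesssim r^QR^{m+C\varepsilon},
\]
where $C$ depends only on $G$.
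\end{lem}
\begin{proof}
Let $(\ff_1,\dots,\ff_I)$ be the type, and write $a_i=a(\ff_i)$, $b_i=b(\ff_i)$, $c_i=\dim\ff_i$.

The map from $\fk$ to the closed Weyl chamber is Lipschitz. Hence every point of the unit cubes centred in $\Omega$ is conjugate to some $\nu\in\ft$ such that $|\nu|\lesssim R^{1+\varepsilon}$ and $\dist(\nu,\ff_i)\lesssim2^i$ for all $i$. These $\nu$ form a set of measure $O(R^{C\varepsilon}\prod_i2^{c_i})$. On this set, if a root $\alpha$ of $\fk$ is nonzero on exactly $j$ of the $\ff_i$, then $|\alpha(\nu)|\lesssim2^jR^\varepsilon$. Exactly $a_i$ roots of $\fk$ are nonzero on $\ff_i$. So Weyl's integration formula gives
\begin{equation}\label{eq:card}
\#\Omega\lesssim R^{C\varepsilon}\prod_{i=1}^I2^{a_i+c_i}.
\end{equation}

For $t\geq1$, let $E(t)$ be the subset of $G$ where $|x|\leq t$, $\dist(\kappa,1)\leq tr^2$, and
\[
\dist(x,\fp^{\ff_i})\leq2^{-i}t,\qquad\dist(\kappa,K_{\ff_i})\leq2^{-i}tr^2\qquad(1\leq i\leq I).
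\]
Every point of $E_\Omega$ is $K$-conjugate to a point of $E(R^\varepsilon)$. The spaces $\fp^{\ff_i}$ and the groups $K_{\ff_i}$ increase with $i$, and have codimensions $b_i$ and $a_i+c_i$. By Lemma \ref{lem:chain},
\begin{equation}\label{eq:vol}
|E(t)|\lesssim t^dr^Q\prod_{i=1}^I2^{-a_i-b_i-c_i}.
\end{equation}
By the same lemma, the set $U$ of $l\in K$ such that $\dist(l,K^{\ff_i})\leq2^{-i}$ for all $i$ has measure comparable to $\prod_i2^{-a_i}$.

Conjugation by $K^{\ff_i}$ preserves $\fp^{\ff_i}$ and $K_{\ff_i}$. Conjugation by an element within distance $2^{-i}$ of the identity moves $x$ by $O(2^{-i}|x|)$ and $\kappa$ by $O(2^{-i}\dist(\kappa,1))$. Therefore $lE(t)l^{-1}\subseteq E(Ct)$ for $l\in U$. So, for each $g\in E_\Omega$, the set of $l\in K$ such that $lgl^{-1}\in E(CR^\varepsilon)$ contains a translate of $U$. By Fubini's theorem,
\[
|E_\Omega|\lesssim|E(CR^\varepsilon)|\prod_{i=1}^I2^{a_i}.
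\]
Together with \eqref{eq:card} and \eqref{eq:vol}, this gives $\#\Omega\,|E_\Omega|\lesssim r^QR^{C\varepsilon}\prod_i2^{a_i-b_i}$. The product is at most $R^m$, by Lemma \ref{lem:flats}(ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:kernel}]
Let $\Phi$ be as in Proposition \ref{prp:planch}. The convolution kernel of $\Phi(h^2D^2)$ is $u=\sum_\mu u_\mu$. We claim that
\begin{equation}\label{eq:wL1}
\int_G|u|\,e^{-\rho|X|}\,dg\lesssim\tau^CR^{(d+m)/2+\varepsilon}.
\end{equation}
Note that $\varpi_\mu>R^\varepsilon$ everywhere if $|\mu|>R^{1+\varepsilon}$. So, by \eqref{eq:haar} and the Cauchy--Schwarz inequality, the integral is at most
\[
\sum_\Omega|E_\Omega|^{1/2}\Bigl\|\sum_{\mu\in\Omega}u_\mu\Bigr\|_2+\sum_\mu\|\varpi_\mu^{3n}u_\mu\|_2\Bigl(\int_{\varpi_\mu>R^\varepsilon}\varpi_\mu^{-6n}\,d\kappa\,dX\Bigr)^{1/2},
\]
where the first sum is over the types. Recall that $Br^{Q/2}=R^{d/2}$. By Proposition \ref{prp:planch}(i) and Lemma \ref{lem:count}, the first sum is $O(R^{(d+m)/2+C\varepsilon})$. Since $\varpi_\mu\geq1+|x|+r^{-2}\dist(\kappa,1)$, for $n>d$ the square root in the second sum is
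\[
O\bigl(r^{Q/2}R^{-\varepsilon n}(1+|\mu|/R)^{-n}\bigr).
\]
By Proposition \ref{prp:planch}(ii), that sum is $O(\tau^CR^{d/2+2+d_2-\varepsilon n})$. Taking $n$ large and renaming $\varepsilon$ gives \eqref{eq:wL1}.

Now let $F$, $\ell$, $\lambda$ be as in the statement, and put $r=\min\{\ell,1\}$ and $\tau=\max\{\ell,1\}^2$. Since $F$ is reproduced by convolution with a Schwartz function at the scale $1/\ell\leq\lambda$,
\[
|F^{(j)}(z)|\lesssim\ell^j(1+|z|/\lambda)^{-Q}.
\]
Split $F$ smoothly into even pieces indexed by $h=r,r/2,r/4,\dots$, the first supported where $|z|\leq1/r$ and the others where $1/(4h)\leq|z|\leq1/h$. Each piece has the form $(1+(h\lambda)^{-1})^{-Q}\Phi(h^2z^2)$, with $\Phi$ as in Proposition \ref{prp:planch}. For the first piece, where $R=1$, we use here the fact that an even function of class $C^{2j}$ is a function of $z^2$ of class $C^j$, with control of the norms. The kernel of $F(D)$ is supported where $|X|\leq|g|\leq\ell$. Hence, by \eqref{eq:wL1}, its $L^1$ norm is at most a constant times
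\[
e^{\rho\ell}\tau^C\sum_h(r/h)^{(d+m)/2+\varepsilon}(1+(h\lambda)^{-1})^{-Q}\lesssim e^{\rho\ell}\tau^C(r\lambda)^{(d+m)/2+\varepsilon}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $p<2$ and $\|F\|_{W,s}=1$. If $k$ is rapidly decreasing and all its moments vanish, then Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Bigl|\int_\R f(z-y/t)\,k(y)\,dy\Bigr|\lesssim\|f\|_{(s)}(1+t|z|)^{-s}\qquad(z\in\R,\ 0<t\leq1).
\end{equation}

Take an even $\omega\in C_c^\infty((-3/4,3/4))$ such that $\sum_{n\in\Z}\omega(\cdot-n)=1$. Let $F^{t}$, for $0<t\leq1$, and $F_n$, for $n\geq1$, be obtained by multiplying $\hat F$ by $\omega(\cdot/t)$ and by $\omega(\cdot-n)+\omega(\cdot+n)$ respectively. Take also an even $\beta$ such that $\hat\beta\in C_c^\infty((-1,1))$ and $1-\beta$ vanishes at $0$ to an order greater than $s+1$. Put $\eta_1=\beta$ and $\eta_\lambda=\beta(\cdot/\lambda)-\beta(2\cdot/\lambda)$ for $\lambda=2,4,\dots$. Then
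\[
F=\sum_R\sum_{\lambda\geq R}F_{\lambda,R}+\sum_{n\geq1}\sum_\lambda\eta_\lambda F_n,
\]
where $R$ and $\lambda$ run over $1,2,4,\dots$, and
\[
F_{\lambda,1}=\eta_\lambda F^{1/\lambda},\qquad F_{\lambda,R}=\eta_\lambda\,(F^{R/\lambda}-F^{R/(2\lambda)})\quad(R\geq2).
\]

We start with the second double sum. Choose $W'\in(2\rho\gamma,W)$. The function $F_n$ is the sum of $F*(e^{in\cdot}\check\omega)$ and its reflection. Shifting the contour, we write this convolution as
\[
e^{-nW'}\int_\R F(z-y-iW')\,e^{iny}\check\omega(y+iW')\,dy.
\]
All the moments of $e^{iny}\check\omega(y+iW')$ vanish, so $|F_n(z)|\lesssim e^{-nW'}(1+|z|)^{-s}$ by \eqref{eq:taylor}. Hence $|\eta_\lambda F_n(z)|\lesssim e^{-nW'}\lambda^{-s}(1+|z|/\lambda)^{-Q}$. We interpolate between the $L^2$ bound and Proposition \ref{prp:kernel} with $\ell=n+3$, and obtain
\[
\|(\eta_\lambda F_n)(D)\|_{L^p\to L^p}\lesssim e^{-nW'}\lambda^{-s}\bigl(\lambda^{(d+m)/2+\varepsilon}n^Ce^{\rho n}\bigr)^{2\gamma}.
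\]
This is summable in $n$ and $\lambda$ when $\varepsilon$ is small.

As for the first double sum, \eqref{eq:taylor} gives
\[
|F_{\lambda,R}(z)|\lesssim R^{-s}(1+|z|/\lambda)^{-Q-2},\qquad\sum_\lambda|F_{\lambda,R}(z)|\lesssim R^{-s}.
\]
So $S_R=\sum_\lambda F_{\lambda,R}(D)$ has norm $O(R^{-s})$ on $L^2$. The kernel $k_\lambda$ of $F_{\lambda,R}(D)$ is supported where $|g|\leq3R/\lambda\leq3$. Put $C_R=R^{(d+m)/2+\varepsilon-s}$. Then
\[
\|k_\lambda\|_1\lesssim C_R,\qquad\|\tilde Y_ik_\lambda\|_1=\|Y_ik_\lambda\|_1\lesssim\lambda C_R.
\]
The first bound is Proposition \ref{prp:kernel}. For the second, apply the proposition to $(1+\lambda^{-2}\opL)F_{\lambda,R}(D)$, and note that $Y_i(1+\lambda^{-2}\opL)^{-1}$ has norm $O(\lambda)$ on $L^1$, by \eqref{eq:heat}. Consequently
\[
\sum_\lambda\int_{|g|>2|y|}|k_\lambda(y^{-1}g)-k_\lambda(g)|\,dg\lesssim C_R\sum_{\lambda\leq3R/|y|}\min\{1,\lambda|y|\}\lesssim C_R\log(2R).
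\]
The kernels are supported in a fixed ball, and $G$ is locally doubling. So, by the Calder\'on--Zygmund theorem, $S_R$ is of weak type $(1,1)$ with constant $O(C_R\log(2R))$. By interpolation,
\[
\|S_R\|_{L^p\to L^p}\lesssim R^{(d+m+4\varepsilon)\gamma-s},
\]
which is summable in $R$ when $\varepsilon$ is small.
\end{proof}

\section{Necessary conditions}\label{s:nec}

In this section we prove Theorem \ref{thm:nec}. Let $G_0$ be the $2$-step group $\fp\times\fk$ with the product $(x,u)(x',u')=(x+x',u+u'+[x,x']/2)$. Let $\opL_0$ be its sub-Laplacian, and let $q_\zeta$ be the kernel of $e^{-\zeta\opL_0}$ for $\Re\zeta>0$. The main step is the following lower bound.

\begin{prp}\label{prp:lower}
Suppose that $G$ is not quasi-split. There is $C$ such that, for all $\varepsilon>0$ and all sufficiently large $R$,
\[
\int_{|x|\leq CR,\ |u|\leq CR^2}|q_{2+iR}(x,u)|\,dx\,du\gtrsim R^{(d+1)/2-\varepsilon}.
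\]
\end{prp}

Like the bound $R^{d/2}$ in \cite{MM}, it is derived from Mehler's formula. The extra power comes from momenta that tend to infinity along the line provided by the next lemma, and along its conjugates. Recall that $\fk$ acts faithfully on $\fp$.

\begin{lem}\label{lem:f}
If $\fm$ is not abelian, then there is $f\in\fm$, not central in $\fm$, such that $i\ad f$ has integer eigenvalues and the centraliser of $\fp^f$ in $\fk$ is $\R f$.
\end{lem}
\begin{proof}
The algebra $[\fm,\fm]$ acts nontrivially on some restricted root space $\fg_\alpha$. The centraliser of $\ker\alpha$ in $\fg$ has a unique noncompact simple ideal $\fg_1$, of real rank one. Then $\fm=\fm_1\oplus\fm'$, where $\fm'$ is an ideal that centralises $\fg_1$, and $\fm_1=\fm\cap\fg_1$ is not abelian. So the symmetric space of $\fg_1$ is one of the hyperbolic spaces
\[
H^n_\R\ (n\geq4),\qquad H^n_\C\ (n\geq3),\qquad H^n_{\mathbb H}\ (n\geq2),\qquad H^2_{\mathbb O}.
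\]
Let $\fq_1\supseteq\fa\cap\fg_1$ be the tangent space to a totally geodesic $H_\R^{n-2}$, $H_\C^{n-1}$, $H_\C^n$, or $H_\R^6\subseteq H^1_{\mathbb O}$ respectively. In each case the centraliser of $\fq_1$ in $\fm_1$ is a line $\R f_1$ that is not central in $\fm_1$. (In the last case, it is the subalgebra of $\fm_1=\mathfrak{so}(7)$ that fixes $\R^5\subseteq\R^7$.) Thus the centraliser of $\fa+\fq_1$ in $\fk$ is $\R f_1\oplus\fm'$.

Among the subspaces $\fq$ of $\fp$ that contain $\fa+\fq_1$ and whose centraliser $\fs$ in $\fk$ is not contained in $\fm'$, choose a maximal one. Then $\fs\cap\fm'$ is an ideal of codimension $1$ in $\fs$, so its orthogonal complement $\R f$ is central in $\fs$. Suppose that $0\neq f'\in\fs\cap\fm'$. There is a plane in $\fp$, invariant under $f$ and $f'$, on which $f'$ acts nontrivially. Some $f+tf'$ annihilates this plane, and adding the plane to $\fq$ contradicts maximality. Hence $\fs=\R f$, and $\fq=\fp^f$ by maximality. The component of $f$ in $\fm_1$ is a nonzero multiple of $f_1$, so $f$ is not central. Finally, $\fs$ is the Lie algebra of a closed subgroup of $K$, so $f$ may be normalised as required.
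\end{proof}

Fix such an $f$, and set
\[
\fq=\fp^f,\qquad\fq^\perp=\fp\ominus\fq,\qquad\fh=\fk^f\ominus\R f,\qquad\fw=\fk\ominus\fk^f.
\]
Let $a=\dim\fw$ and $b=\dim\fq^\perp$. Since $\fa\subseteq\fq$, formula \eqref{eq:signature} for $\fg$ and $\fg^f$ gives
\begin{equation}\label{eq:gap}
a-b=\dim\fm-\dim\fm^f\geq2.
\end{equation}
For $\nu\in\fk$, let $J_\nu$ be the hermitian operator $i\ad\nu$ on $\fp_\C$. For $y\in\fp$, define
\[
S(\nu,y)=\tfrac14\langle(J_\nu\cot J_\nu)y,y\rangle,
\]
and let $S_0$ be the restriction of $S$ to $\fh\times\fq$.

\begin{lem}\label{lem:S0}
There are $\eta_1\in\fh$, arbitrarily small, and $y_0\in\fq$ such that $\nabla^2_{\eta_1}S_0(\eta_1,y_0)$ is nondegenerate, and no nonzero element of $\fw$ commutes with both $y_0$ and $U=\nabla_{\eta_1}S_0(\eta_1,y_0)$.
\end{lem}
\begin{proof}
The nondegeneracy is due to Martini and M\"uller \cite{MM}; we include a proof. Let $J$ and $J'$ be the restrictions to $\fq_\C$ of $J_{\eta_1}$ and $J_{\eta'}$, where $\eta'\in\fh$. Choose $\eta_1$ small and such that $J$ has as many distinct eigenvalues as possible, and choose $y_0$ with a nonzero component in each eigenspace. By the partial fraction expansion of the cotangent, the second derivative of $S_0$ in the direction $\eta'$ is
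\[
-\frac12\sum_{n\neq0}\langle n\pi(n\pi-J)^{-1}y_n,y_n\rangle,\qquad y_n=J'(n\pi-J)^{-1}y_0.
\]
If this vanishes, then so do all the $y_n$, and $J'$ annihilates all the spectral components of $y_0$. Then every eigenvalue of $J$ is an eigenvalue of $J+tJ'$, for all $t\in\R$, and by maximality there are no others. This forces $J'=0$, so $\eta'=0$. Hence the Hessian is negative definite.

It follows that $(\eta_1,y_0)\mapsto(U,y_0)$ is open near this point. The second condition defines a Zariski open subset of $\fh\times\fq$, so it remains to see that this subset is nonempty. Let $\ft_\fm\ni f$ be maximal abelian in $\fm$. Since $\fa+\ft_\fm$ is a Cartan subalgebra, there is $U_0\in\ft_\fm\ominus\R f$ that acts with simple spectrum on each of the spaces $\fg_\alpha^f$. Take cyclic vectors $U_\alpha\in\fg_\alpha^f$ for $\ad U_0$, put $U=U_0+\sum_{\alpha>0}(U_\alpha+\theta U_\alpha)$, and let $y_0$ be regular in $\fa$. An element of $\fk$ that commutes with $y_0$ lies in $\fm$. If it also commutes with $U$, then it commutes with $U_0$ and all the $U_\alpha$, hence with all the $\fg_\alpha^f$, and hence with $\fq$. So it lies in $\R f$.
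\end{proof}

We now study $S$ at the points
\begin{equation}\label{eq:coords}
\nu=\Lambda f+\eta,\qquad y=y_0+\Lambda^{-1}y_1,
\end{equation}
where $\Lambda\in\pi\Z$ is large and positive, while $\eta\in\fk$, $y_0\in\fq$ and $y_1\in\fq^\perp$ are bounded. Write $\eta=\eta_1+\eta_2$, where $\eta_1\in\fh$ and $\eta_2\in\R f\oplus\fw$.

\begin{lem}\label{lem:S1}
There is an open ball of points $(\eta,y_0,y_1)$ on which
\[
S(\nu,y)=S_0(\eta_1,y_0)+\Lambda^{-1}S_1(\eta,y_0,y_1)+O(\Lambda^{-2})
\]
in the $C^\infty$ topology, $\nabla^2_{\eta_2}S_1$ is nondegenerate, and the conclusions of Lemma \ref{lem:S0} hold.
\end{lem}
\begin{proof}
Write $\eta_2=\sigma f+[z,f]$, where $\sigma\in\R$ and $z\in\fw$. By the implicit function theorem, $\nu=\Ad(\exp(z'/\Lambda))(\Lambda f+\xi)$, where $z'\in\fw$ and $\xi\in\fk^f$ depend smoothly on $(\eta,\Lambda^{-1})$, and
\[
z'=z+O(\Lambda^{-1}),\qquad\xi=\sigma f+\eta_1-(2\Lambda)^{-1}\Pi[z,[z,f]]+O(\Lambda^{-2}).
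\]
Here $\Pi$ is the projection onto $\fk^f$. The components of $\Ad(\exp(-z'/\Lambda))y$ in $\fq$ and $\fq^\perp$ are
\[
y_0+O(\Lambda^{-2})\qquad\text{and}\qquad\Lambda^{-1}y'+O(\Lambda^{-2}),\qquad\text{where }y'=y_1-[z,y_0].
\]
Now $S$ is $K$-invariant, and $\cot J_{\Lambda f+\xi}=\cot J_\xi$ on $\fq^\perp$. So, away from the poles of the cotangent, the expansion holds with
\[
S_1=\tfrac12\langle[U,z],[f,z]\rangle+\tfrac14\langle C_\sigma y',y'\rangle,\qquad C_\sigma=J_f\cot(\sigma J_f+J_{\eta_1})\big|_{\fq^\perp}.
\]

Fix $\eta_1,y_0$ as in Lemma \ref{lem:S0}. The Hessian of $S_1$ in $z$ is meromorphic in $\sigma$. When $\Im\sigma>0$, the imaginary part of $C_\sigma$ is negative definite. Hence an element $z\in\fw_\C$ of the kernel of this Hessian satisfies $[z,y_0]=0$, and then also $[f,[U,z]]=0$. As $\ad f$ is invertible on $\fw$, it follows that $[U,z]=0$ and $z=0$. Therefore the Hessian in $z$ is nondegenerate for generic real $\sigma$.

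Pick such a $\sigma_0$, and pick $z_0,y_1$ such that $y'\neq0$. Add to $S_1$ a linear function of $z$, independent of $\sigma$, so that $z_0$ is the critical point in $z$ when $\sigma=\sigma_0$. The critical value $g(\sigma)$ is meromorphic and $\pi$-periodic, and
\[
g'(\sigma_0)=\tfrac14\langle\partial_\sigma C_\sigma|_{\sigma=\sigma_0}\,y',y'\rangle<0.
\]
So $g''$ does not vanish identically. But $g''$ is the Schur complement of the Hessian in $z$ within the Hessian in $(z,\sigma)$. Hence the latter is nondegenerate at some real point, and we take a small ball around that point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:lower}]
Put $q(y,v)=R^Qq_{2+iR}(Ry,R^2v)$ and $\omega=1-2i/R$. Then $q$ is invariant under $\Ad(K)$, and $|q|\leq R^Q\|q_1\|_2^2$. Mehler's formula (see \cite{MM}) reads
\begin{gather*}
q(y,v)=cR^{d_1/2+d_2}\int_\fk e^{iR\langle\nu,v\rangle}E(\nu,y)\,d\nu,\\
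E(\nu,y)=\det\Bigl(\frac{J_\nu}{\sin\omega J_\nu}\Bigr)^{1/2}\exp\Bigl(\frac{iR}{4}\langle J_\nu\cot(\omega J_\nu)y,y\rangle\Bigr),
\end{gather*}
with a nonzero complex constant $c$. Take $\Lambda\in\pi\Z$ such that $\Lambda\simeq R^{1-\varepsilon}$, and use the coordinates \eqref{eq:coords}. On a small ball as in Lemma \ref{lem:S1},
\[
E=\Lambda^{b/2}\,E_0\,e^{iRS},
\]
where $E_0$ and $1/E_0$ are bounded in $C^\infty$, uniformly in $R$. To see this, conjugate $\nu$ to $\Lambda f+\xi$ as above. On $\fq$, replacing $\omega$ by $1$ changes the exponent by $O(1)$. On $\fq^\perp$, it changes the cotangent by $O(\Lambda/R)$, and this is multiplied by a factor of size $R\cdot\Lambda\cdot\Lambda^{-2}$.

Let $\chi\geq0$ be a nonzero smooth function of $(\eta,y_0,y_1)$ with small support in this ball, and set
\[
\psi(y,v)=\int_\fk e^{iR\langle\nu,v\rangle}E(\nu,y)\,\chi\,d\nu.
\]
By Plancherel's theorem in $v$, and since $dy=\Lambda^{-b}dy_0\,dy_1$,
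\begin{equation}\label{eq:pair}
\Bigl|\iint q\,\overline\psi\,dy\,dv\Bigr|\simeq R^{d_1/2}.
\end{equation}
Next,
\begin{equation}\label{eq:disp}
|\psi|^2\lesssim\Lambda^{a+b+1}R^{-d_2}.
\end{equation}
Indeed, write $|\psi|^2$ as a double integral over $\eta$ and $\eta+\eta'$. By Lemma \ref{lem:S1}, the gradient in $\eta$ of the resulting phase has size comparable to $R|\eta_1'|+R\Lambda^{-1}|\eta_2'|$, and the higher derivatives are bounded by multiples of this quantity. Integration by parts in $\eta$, followed by integration in $\eta'$, gives \eqref{eq:disp}, because $\eta_2'$ ranges over a space of dimension $a+1$.

Let $z_*$ be the value of $(y_0,-U)\in\fq\times\fh$ at a point of the support of $\chi$. Let $\mathcal E$ be the set of points $(y,v)$ within a small fixed distance of $z_*$ and within distance $C/\Lambda$ of $\fq\times\fh$. If $C$ is large and the support of $\chi$ is small enough, then outside $\mathcal E$ we have $|\psi|\lesssim R^{-N}(1+|v|)^{-N}$ for all $N$. This follows by integrating by parts in $\eta_2$ when $v$ is far from $\fh$, and in $\eta_1$ when the component of $v$ in $\fh$ is far from $-U$. Hence \eqref{eq:pair} and \eqref{eq:disp} give
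\[
\int_{\mathcal E}|q|\gtrsim R^{d/2}\Lambda^{-(a+b+1)/2}.
\]

By Lemma \ref{lem:S0}, the map $Z\mapsto([Z,y_0],-[Z,U])$ is injective on $\fw$, and its range is orthogonal to $\fq\times\fh$. So, for every $z\in\fp\times\fk$, the set of $Z$ in a small fixed ball of $\fw$ such that $\Ad(\exp Z)z\in\mathcal E$ has diameter $O(1/\Lambda)$. By Fubini's theorem, the set of $l\in K$ such that $\Ad(l)z\in\mathcal E$ has measure $O(\Lambda^{-a})$. Since $q$ is invariant,
\[
\int_{\Ad(K)\mathcal E}|q|\gtrsim\Lambda^a\int_{\mathcal E}|q|\gtrsim R^{d/2}\Lambda^{(a-b-1)/2}\geq R^{d/2}\Lambda^{1/2},
\]
by \eqref{eq:gap}. The set $\Ad(K)\mathcal E$ is bounded, and the proposition follows by rescaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
In the coordinates $(x,u)\mapsto\exp(hx+h^2u)$, the coefficients of $h^2D^2$ converge smoothly to those of $\opL_0$ as $h\to0$. By transplantation \cite[Section 5]{M}, for all even continuous $F$ vanishing at infinity,
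\[
\|F(\sqrt{\opL_0})\|_{L^p\to L^p}\leq\liminf_{h\to0}\|F(hD)\|_{L^p\to L^p}.
\]
Suppose that $F$ is even and entire, and rapidly decreasing on each horizontal strip. Then $F(\cdot+ihy)\to F$ in the Schwartz space, uniformly for $|y|<W$. So \eqref{eq:main} implies that
\begin{equation}\label{eq:model}
\|F(\sqrt{\opL_0})\|_{L^p\to L^p}\lesssim\sup_{t>0}\|F(t\,\cdot)\|_{C^s([1/2,2])}.
\end{equation}
This extends by density to all even Schwartz functions, and then, by truncation and regularisation, to all $F$ for which the right-hand side is finite. By \cite[Theorem 1.1]{MMN}, a scale-invariant $L^\infty$ Sobolev condition can imply $L^p$-boundedness of the functions of a sub-Laplacian on a $d$-dimensional manifold only if its order is at least $d\gamma$. Such a condition of any order greater than $s$ controls the right-hand side of \eqref{eq:model}. Hence $s\geq d\gamma$.

Finally, take $F(z)=e^{-(1+iR)z^2}$ in \eqref{eq:model}, and apply the operator to $q_1$. This gives $\|q_{2+iR}\|_p\lesssim R^s$. By H\"older's inequality, the integral in Proposition \ref{prp:lower} is $O(R^{s+Q(1-1/p)})$. If $G$ is not quasi-split, it follows that $s+Q(1-1/p)\geq(d+1)/2$.
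\end{proof}

\end{document}
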